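\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cy}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Dist}{\mathrm{Dist}}
\newcommand{\tsp}{\mathrm{tsp}}
\newcommand{\cx}{\mathrm{cx}}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\RR}{\mathcal R}

\begin{document}

\title{Distortion functions of subgroups of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A finitely generated subgroup of a finitely generated group carries two word metrics, and its distortion function measures the discrepancy between them. We show that when the ambient group is hyperbolic, the logarithm of this function is a space complexity, and that every space complexity of the appropriate kind arises in this way.

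Let $N\le G$ be finitely generated groups with word lengths $|\cdot|_N$ and $|\cdot|_G$. The \emph{distortion function} is
$$\Dist_N^G(n)=\max\{|g|_N : g\in N,\ |g|_G\le n\},$$
where a value $0$ is replaced by $1$. For non-decreasing functions we write $f\preceq g$ if there is a positive integer $c$ with
\begin{equation}\label{prec}
f(n)\le cg(cn)+cn\quad\text{for all } n\ge1,
\end{equation}
and $f\sim g$ if $f\preceq g\preceq f$. The equivalence class of $\Dist_N^G$ is independent of the generating sets. Logarithms are to base $2$.

Which functions are distortion functions in hyperbolic groups? The study of this question goes back to Gromov \cite[\S3]{Gr}. There is a gap at the bottom: a subexponential distortion function is linear (I.~Kapovich \cite[Proposition 2.6]{K}, following Gromov). Free subgroups can be distorted like iterated exponentials \cite{Mi,BBD}, like Ackermann functions \cite{BDR}, and like $2^{n^\beta}$ for every rational $\beta>1$ \cite{DR1}. The construction of Rips \cite{Ri} gives normal subgroups whose distortion has no recursive bound.

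The most general realization theorem known to us is a recent one of Dani and Riley \cite{DR2}, based on \cite{SBR}. If $T(n)\ge n$ is the time function of a non-deterministic Turing machine and $T^3$ is superadditive, then $2^{T^3}$ is equivalent to the distortion function of a normal subgroup of a hyperbolic group. In particular, they realize $2^{n^\beta}$ for every $\beta\ge3$ whose first $m$ digits can be computed in time $C2^{2^{Cm}}$. Their subgroups are not finitely presented, the irrational exponents below $3$ are not reached, and no converse is given.

We obtain a necessary and sufficient condition. It uses a complexity measure of Ruzzo \cite{Ru}. Let $M$ be an alternating Turing machine. Each non-halting configuration is either existential, with one or two successors, or universal, with exactly two. An \emph{accepting tree} for an input $w$ is a finite rooted tree labeled by configurations, with the initial configuration at the root. The only child of an existential vertex is one of its successors, the children of a universal vertex are both of its successors, and all leaves are accepting.

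The \emph{tree space} $\tsp_M(w)$ is the least $s$ such that $w$ has an accepting tree with at most $2^s$ vertices, all labeled by configurations of length at most $s$. (The input tape is part of a configuration.) Put
$$A_M(n)=\max\{\tsp_M(w): M \text{ accepts } w,\ |w|\le n\},$$
with $\max\emptyset=0$. The machine need not halt on other inputs, so $A_M$ need not be recursive. If there are no universal configurations, then $A_M$ is equivalent to the ordinary space function $S_M$, because a computation in space $s$ without repetitions has $2^{O(s)}$ steps.

\begin{theorem}\label{main}
For a non-decreasing function $g$, the following are equivalent.
\begin{enumerate}
\item[(a)] $g\sim\log\Dist_N^G$ for a finitely generated subgroup $N$ of a hyperbolic group $G$.
\item[(b)] $g\sim A_M$ for an alternating Turing machine $M$.
\end{enumerate}
In (a) one may require that $G$ has a finite $C'(1/12)$ presentation, that $N$ is $3$-generated, and that $\Dist_N^G\succeq2^n$.
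\end{theorem}

Passing to the logarithm loses some information in general. Nothing is lost under a regularity hypothesis like the one in \cite{DR2}. Recall that $g$ is \emph{superadditive} if $g(m+n)\ge g(m)+g(n)$.

\begin{cy}\label{exact}
Let $g(n)\ge n$ be superadditive. Then $2^g$ is equivalent to the distortion function of a finitely generated subgroup of a hyperbolic group if and only if $g\sim A_M$ for some alternating machine $M$.
\end{cy}

For deterministic machines the subgroup can be taken free, and one ambient group serves for all of them.

\begin{theorem}\label{free}
There is a hyperbolic group $G_0$, with a finite $C'(1/12)$ presentation and elements $x,y$, having the following property. For every deterministic Turing machine $M$ there is $z\in G_0$ such that $N=\langle x,y,z\rangle$ is free of rank $3$ and
$$\log\Dist_N^{G_0}\sim S_M,\qquad \Dist_N^{G_0}\succeq2^n.$$
If $S_M$ is equivalent to a superadditive function $g(n)\ge n$, then $\Dist_N^{G_0}\sim2^g$. The language accepted by $M$ reduces in linear time to the membership problem for $N$.
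\end{theorem}

Let $T$ be a non-deterministic time function. By trying all computations of length $1,2,\dots$ in turn, one sees that $T$ and $T^3$ are equivalent to deterministic space functions. So all the functions of \cite{DR2} occur for free subgroups of $G_0$, and so does $2^T$ for superadditive $T(n)\ge n$. Our subgroups, unlike theirs, are not normal. Other examples are $2^{n\log n}$ and $2^{n\log\log n}$. We do not know whether every function in Theorem \ref{main} is realized by a free subgroup.

The possible exponents can now be listed. As in \cite{O}, a real number $\beta$ is \emph{computable with space $2^{2^m}$} if a deterministic machine, given $m$, finds a binary rational within $O(2^{-m})$ of $\beta$, using at most $2^{2^m}$ cells for all large $m$.

\begin{cy}\label{beta}
For a real number $\beta>0$, the following are equivalent.
\begin{enumerate}
\item[(a)] $2^{n^\beta}$ is equivalent to the distortion function of a finitely generated subgroup of a hyperbolic group.
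\item[(b)] $2^{n^\beta}$ is equivalent to the distortion function of a free subgroup of rank $3$ in $G_0$.
\item[(c)] $\beta\ge1$, and $\beta$ is computable with space $2^{2^m}$.
\end{enumerate}
\end{cy}

For instance, $\beta$ may be $\sqrt2$, $e$, or any algebraic number $\ge1$. There are also algorithmic consequences.

\begin{cy}\label{member}
(a) If $N$ is a finitely generated subgroup of a hyperbolic group $G$ and $\Dist_N^G\preceq2^{n^d}$ for some $d$, then the membership problem for $N$ is in PSPACE.

(b) The group $G_0$ has a free subgroup of rank $3$ with distortion $\sim2^n$ and PSPACE-complete membership problem.

(c) The group $G_0$ has a free subgroup of rank $3$ with undecidable membership problem.
\end{cy}

Our starting point is Olshanskii's treatment of space functions of groups \cite{O}. A group that simulates a machine runs it in both directions, and it runs it from every configuration. One therefore has to control the space used from \emph{all} accepted configurations, and to make sure that backward steps accept nothing new. In \cite{O} this is achieved by padding a deterministic machine. We follow that plan with two changes. For Theorem \ref{free} the padding is added deterministically, so that the accepted configurations form a tree; this is what makes the subgroup free. For Theorem \ref{main} we need inferences that cannot be reversed, and we get them by using every premise twice. The proof of Corollary \ref{beta} follows the proof of the corresponding criterion in \cite{O}, which rests on Savitch's recursion \cite{Sa}.

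The group is modeled on Boone's \cite{Bo}, in which an auxiliary letter is doubled whenever it passes a tape letter. We replace the doubling by small cancellation words, as in \cite{Ri}. The group becomes hyperbolic, and a step of the machine on a tape of length $s$ contributes a word of length $2^{O(s)}$ to the subgroup. To control all elements of the subgroup, we describe a folded graph in the sense of Stallings \cite{St} in which their geodesics can be read. Closing up long pieces of relators in such a graph is a technique found in the work of McCammond and Wise \cite{MW}. The simulation of one-way inferences by symmetric ones has precedents in complexity theory \cite{AM,AL}.

\section{Machines}

\subsection{Definitions}

The letter $C$ stands for a positive constant that may change from line to line. It may depend on the machine, the group and the subgroup, but not on $n$ or on the words under consideration.

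A \emph{tape} is a pair $u=(u_1,u_2)$ of words in a finite alphabet $\Gamma$. Its length is $|u|=|u_1|+|u_2|+2$. A \emph{replacement} $(l_1,l_2)\to(r_1,r_2)$ applies to the tapes $(l_1w_1,l_2w_2)$ and turns them into $(r_1w_1,r_2w_2)$.

Our \emph{one-tape machines} work on a finite word, to which they may add cells and from which they may delete cells. We encode the word as a tape. The part to the left of the head, read backwards, is $u_1$, and the rest is $u_2$. An end marker $\bot$ is appended to both. Tapes in which $\bot$ occurs exactly at the ends of $u_1$ and $u_2$ are \emph{proper}. We write $\tau(f)=(\bot,f\bot)$ for the word $f$ with the head at its left end.

A configuration is a pair $c=(p,u)$ consisting of a state and a proper tape, and $|c|=|u|$. A command consists of an old state, a new state and a replacement. In a replacement, $l_i$ and $r_i$ either both avoid $\bot$ or both contain it exactly once, at the end. Thus properness is preserved in both directions. The \emph{space} of a run is the largest length of a configuration in it.

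\subsection{A machine with controlled space on all configurations}

For a deterministic Turing machine $M$ and an accepted input $w$, let $space_M(w)$ be the largest length of a configuration in the run on $w$.

\begin{lemma}\label{restart}
There is a deterministic one-tape machine $\RR$ with the following property. For every deterministic Turing machine $M$ there are a halting configuration $c_M$ of $\RR$ and a map $w\mapsto c(w)$, computable in linear time, from inputs of $M$ to configurations of $\RR$, such that:
\begin{enumerate}
\item[(a)] the run from $c(w)$ reaches $c_M$ if and only if $M$ accepts $w$, and then its space is at least $space_M(w)/C$;
\item[(b)] if the run from any configuration $c$ reaches $c_M$, then its space is at most $C(|c|+S_M(|c|))$.
\end{enumerate}
\end{lemma}

\proof Fix a universal machine $U$ with one semi-infinite tape and blank symbol $\Box$. For every $M$ there is a binary word $P$ such that, for binary $v$, the machine $U$ accepts $P\#v$ exactly when $v$ is the letter-by-letter code of an input $w$ accepted by $M$. The usual simulation then visits between $space_M(w)/C$ and $C\,space_M(w)$ cells.

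The word of $\RR$ has an upper and a lower track. The machine has three phases.

\emph{Phase 1.} Go to the left end. Sweep to the right, copying the upper track to the lower one, and halt unless the upper track belongs to $\{0,1\}^*\#\{0,1\}^*\Box^*$. Return to the left end.

\emph{Phase 2.} Run $U$ on the lower track. If $U$ tries to leave the right end, append one blank cell and start Phase 1 again. If $U$ accepts, start Phase 3.

\emph{Phase 3.} Go to the right end and delete cells until a cell with upper letter $\#$ has been deleted. Then sweep to the left, blanking the lower track, and halt in a special state.

Let $c_M$ be the configuration at the end of Phase 3 with upper track $P$. Let $c(w)$ be the beginning of Phase 1 with upper track $P\#v$, where $v$ is the code of $w$. Claim (a) is clear.

For (b), note that the length grows only when a cell is appended in Phase 2. Suppose that this happens in the run from $c$. After the first such step the machine begins Phase 1 with length at most $|c|+1$. It passes the test, so its upper track has the form $P'\#v\,\Box^j$. The word $P'$ survives to the end, so $P'=P$. From now on each Phase 2 is a true run of $U$ on $P\#v$, interrupted only for lack of cells. Phase 3 is eventually reached, so $v$ is the code of an accepted input $w$ with $|w|\le|c|$. No cell is appended once the run of $U$ fits, and (b) follows. \endproof

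\subsection{Balanced derivations}\label{bal}

Fix an alternating machine $M$. We describe its accepting trees by derivations of small height. The method is that of \cite{Sa,Ru}.

There are three kinds of \emph{facts}, written as distinguishable words: the empty word; the inputs $w$ of $M$; and the tuples $(s,j,\gamma,\delta)$. In a tuple, $0\le j\le s$ are written in unary, $\gamma$ is a configuration of length at most $s$, and $\delta$ is either such a configuration or the symbol $*$. A \emph{clause} consists of a conclusion and two premises. Premises that are not shown in the following list are empty, and $\varepsilon$ denotes a configuration.
\begin{enumerate}
\item[(i)] $(s,0,\gamma,*)$, if $\gamma$ is accepting; and $(s,0,\gamma,\delta)$, if $\gamma$ is existential and $\delta$ is a successor of it.
\item[(ii)] $(s,j+1,\gamma,\delta)\Leftarrow(s,j,\varepsilon,*)$, if $\gamma$ is universal and its successors are $\delta$ and $\varepsilon$, in either order.
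\item[(iii)] $(s,j+1,\gamma,\delta)\Leftarrow(s,j,\gamma,\varepsilon),\ (s,j,\varepsilon,\delta)$.
\item[(iv)] $(s,j+1,\gamma,\delta)\Leftarrow(s,j,\gamma,\delta)$.
\item[(v)] $w\Leftarrow(s,s,\gamma_w,*)$, where $\gamma_w$ is the initial configuration for $w$.
\end{enumerate}
A fact is \emph{provable} if it follows from the empty word by these clauses. Let $s(w)$ be the least $s$ for which $(s,s,\gamma_w,*)$ is provable.

\begin{lemma}\label{horn}
(a) The number $s(w)$ exists if and only if $M$ accepts $w$, and then $\tsp_M(w)\le s(w)\le C\,\tsp_M(w)$.

(b) Provability of a tuple $(s,j,\gamma,\delta)$ can be decided deterministically in space $O(s^2)$.
\end{lemma}

\proof A \emph{tree from $\gamma$ to $\delta$} is defined like an accepting tree with root $\gamma$, except that one distinguished non-root leaf, the \emph{hole}, is labeled by $\delta$ and need not be accepting. If $\delta=*$, there is no hole. The \emph{size} of the tree is the number of vertices other than the hole. By induction on $j$, a provable tuple $(s,j,\gamma,\delta)$ gives a tree from $\gamma$ to $\delta$ of size at most $2^j$, with configurations of length at most $s$. Hence $\tsp_M(w)\le s(w)$.

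Conversely, we show that a tree of size $m$ gives a provable tuple with $j=O(\log m)$, provided $s$ is at least $j$ and bounds the lengths of the configurations. Size $1$ is covered by (i), and (iv) allows us to raise $j$. Let $m\ge2$.

Suppose there is no hole. Descend from the root, always to a child with the largest subtree, and stop at the first subtree of size at most $2m/3$. Its size exceeds $m/3-1/2$. So cutting there leaves two trees of size at most $5m/6$, which are combined by (iii).

Suppose there is a hole. Cut the tree at all vertices on the path from the root to the hole. Each piece is covered by (i), or is obtained by (ii) from a tree without a hole of size less than $m$. Choose a piece such that the part above it and the part below it both have size at most $m/2$. At most two applications of (iii) put the three parts together.

In both cases, raising $j$ by at most $4$ reduces the problem to trees of size at most $5m/6$. This proves (a).

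For (b), search recursively through the clauses with the given conclusion. The recursion has depth at most $s+1$, and each level stores $O(s)$ letters. \endproof

\subsection{Symmetric systems}

A \emph{linking system} consists of an alphabet $\Gamma$, a finite set of \emph{ports}, a finite set $\Theta$ of \emph{rules}, and an \emph{axiom}. A rule $\theta$ consists of a replacement $u\mapsto\theta u$, a pair $(q,q')$ of distinct \emph{source ports}, and a pair $(\theta q,\theta q')$ of distinct ports. A \emph{statement} is a symbol $[q,q';u]$, where $q,q'$ are ports and $u$ is a tape. It is \emph{trivial} if $q=q'$. The axiom is one fixed non-trivial statement.

A \emph{derivation} is a finite tree of inferences of the following kinds:
\begin{itemize}
\item the axiom, or a trivial statement, with no premises;
\item from $[q,q';u]$ infer $[q',q;u]$;
\item from $[q,q';u]$ and $[q',q'';u]$ infer $[q,q'';u]$;
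\item if $\theta$ has source ports $(q,q')$ and applies to $u$, then from either of $[q,q';u]$ and $[\theta q,\theta q';\theta u]$ infer the other.
\end{itemize}
A derivation is \emph{within $R$} if all its tapes have length at most $R$. For a derivable statement $\sigma$, let $\cx(\sigma)$ be the least $s$ such that $\sigma$ has a derivation within $s$ with at most $2^s$ inferences.

A deterministic one-tape machine $\DD$ with a halting configuration $c_*$ gives a linking system $\LL(\DD,c_*)$. Each state $p$ has two ports $p^0,p^1$. A command with old state $p$ and new state $\tilde p$ becomes a rule with the same replacement, taking $(p^0,p^1)$ to $(\tilde p^0,\tilde p^1)$. For $c=(p,u)$ put $\sigma(c)=[p^0,p^1;u]$. The axiom is $\sigma(c_*)$.

\begin{lemma}\label{det}
Up to the order of the ports, the non-trivial statements of $\LL(\DD,c_*)$ derivable within $R$ are the statements $\sigma(c)$ such that the run from $c$ reaches $c_*$ with space at most $R$. For them $\cx(\sigma(c))\le CR$.
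\end{lemma}

\proof The set of such configurations $c$ is closed under forward steps, because $\DD$ is deterministic and $c_*$ is halting. It is also closed under backward steps to configurations of length at most $R$. So no other statements are derivable within $R$. A run that reaches $c_*$ has no repetitions, so it has at most $2^{CR}$ steps, and reading it backwards gives a derivation. \endproof

\begin{lemma}\label{alt}
For every alternating machine $M$ there are a linking system and statements $\sigma_w$, indexed by the inputs of $M$ and having tapes of length at most $C(|w|+1)$, such that:
\begin{enumerate}
\item[(a)] $\sigma_w$ is derivable if $M$ accepts $w$;
\item[(b)] if $\sigma_w$ is derivable within $R$, then $M$ accepts $w$ and $\tsp_M(w)\le R$;
\item[(c)] every derivable statement $\sigma$ with a tape of length at most $n$ satisfies $\cx(\sigma)\le C(n+A_M(n))$.
\end{enumerate}
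\end{lemma}

\proof Write a clause of Subsection \ref{bal} as a word $e=f_0\$f_1\$f_2$, where $f_0$ is the conclusion. The set of clauses is decidable in linear space. Using several tracks, we can therefore build a deterministic one-tape machine $\DD$ that never adds cells and has distinct states $p_0,p_1,p_2,p_*$ with the following properties. No command applies in state $p_*$. If $e$ is a clause, the run from $(p_i,\tau(e))$ ends at $(p_*,\tau(f_i))$. If $e$ is any other word, this run never reaches the state $p_*$.

Start with $\LL(\DD,c_*)$, where $c_*=(p_*,\tau(\text{empty word}))$. Add three ports $b_1,b_2,b_3$, and put $b_0=p_0^0$ and $b_4=p_0^1$. Add four rules that apply when the head is at the left end and do not change the tape:
\begin{equation}\label{gadget}
\begin{aligned}
(b_0,b_1)&\mapsto(p_1^0,p_1^1), &\qquad (b_1,b_2)&\mapsto(p_1^0,p_1^1),\\
(b_2,b_3)&\mapsto(p_2^0,p_2^1), &\qquad (b_3,b_4)&\mapsto(p_2^0,p_2^1).
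\end{aligned}
\end{equation}
For a fact $f$ put $\sigma_f=\sigma(p_*,\tau(f))$.

Let $e=f_0\$f_1\$f_2$ be a clause. From $\sigma_{f_i}$, $i=1,2$, we derive $\sigma(p_i,\tau(e))$ by reading a run backwards. Then (\ref{gadget}) and transitivity give $[b_0,b_4;\tau(e)]=\sigma(p_0,\tau(e))$, and a forward run gives $\sigma_{f_0}$. Thus
\begin{equation}\label{step}
\begin{array}{c}
\sigma_{f_0}\text{ follows from two copies each of }\sigma_{f_1}\text{ and }\sigma_{f_2}\\
\text{by at most }2^{C|e|}\text{ inferences within }|\tau(e)|.
\end{array}
\end{equation}
With Lemma \ref{horn}(a), this proves (a).

Now fix $R\le\infty$. Call a configuration of length at most $R$ \emph{true} if its run ends at some $(p_*,\tau(f))$, where $f$ is provable using only clauses $e$ with $|\tau(e)|\le R$. Since $\DD$ is deterministic, a command preserves truth in both directions.

For each proper tape $u$ with $|u|\le R$, form a graph on the set of ports. Join $p^0$ to $p^1$ if $(p,u)$ is true. If the head is at the left end, also draw the edges $b_0b_1$ and $b_1b_2$ when $(p_1,u)$ is true, and the edges $b_2b_3$ and $b_3b_4$ when $(p_2,u)$ is true. For improper tapes draw no edges.

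We claim that a pair of ports occurring in a rule is connected by a path only if it is joined by an edge. The only possible cycle is $b_0b_1b_2b_3b_4b_0$, so we must check that this cycle never lacks exactly one edge. Its first four edges are absent in pairs. If all four are present, then $u=\tau(e)$ for a clause $e$ whose premises are provable with the allowed clauses. Hence $(p_0,u)$ is true, and the fifth edge is present too.

By the claim, the set of statements $[q,q';u]$ with $q$ and $q'$ connected in the graph of $u$ is closed under all inferences within $R$. So it contains every statement derivable within $R$. If $\sigma_w$ is one of these, then a clause (v) for $w$ has length at most $R$. Therefore $s(w)\le R$, and (b) follows from Lemma \ref{horn}(a).

For (c), take $R=\infty$ in the above description. A non-trivial derivable statement follows by boundedly many inferences from statements $\sigma(c)$, where $c$ is true and has the same tape. If $|c|\le n$, then $c$ leads in at most $2^{Cn}$ steps to $(p_*,\tau(f))$, where $f$ is provable and $|f|\le n$. The fact $f$ is empty, or a tuple with $s\le n$, or an accepted input. In all cases it has a proof of height at most $h$ using clauses of length at most $h$, where $h=C(n+A_M(n))$. By (\ref{step}), $\sigma_f$ has a derivation within $Ch$ with at most $4^h2^{Ch}$ inferences. \endproof

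\section{Groups and graphs}

\subsection{Construction of the group}

Fix a linking system. The group $G$ will depend on its alphabet, ports and rules, but not on its axiom. Let $\bar\Gamma$ and $\bar\Theta$ be copies of $\Gamma$ and $\Theta$. The generators of $G$ are of two kinds.
\begin{itemize}
\item \emph{Horizontal} letters: the ports, the letters of $\Gamma$ and $\bar\Gamma$, and a letter $k$.
\item \emph{Vertical} letters: the letters of $\Theta$ and $\bar\Theta$, and four \emph{noise} letters $x,y,\bar x,\bar y$.
\end{itemize}
All defining relations have the form
\begin{equation}\label{rel}
A^{-1}vB=Y,
\end{equation}
where $v$ is a vertical letter and $A,B$ are non-empty positive horizontal words. They are listed in the table. There $a$ ranges over $\Gamma$, the rule $\theta\in\Theta$ has replacement $(l_1,l_2)\to(r_1,r_2)$, and $q$ is either of its two source ports.
$$
\begin{array}{c|c|c|l}
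v & A & B & \text{letters of } Y\\ \hline
\theta & q\,\bar l_1 & (\theta q)\,\bar r_1 & \bar x,\ \bar y,\ \bar\theta^{\pm1}\\
\bar\theta & \bar a & \bar a & \bar x,\ \bar y,\ \bar\theta^{\pm1}\\
\bar x,\ \bar y & \bar a & \bar a & \bar x,\ \bar y\\
\bar\theta & k\,l_2 & k\,r_2 & x,\ y\\
\bar x,\ \bar y & k & k & x,\ y\\
x,\ y & a & a & x,\ y
\end{array}
$$

The words $Y$ are chosen as follows. Let $J$ be the number of relations and $h$ the largest length of a left side. Take $\nu\ge2$ so large that $m=10(\nu+h)$ satisfies $10mJ\le2^\nu$. There is a positive word of length $2^\nu$ in two letters in which no subword of length $\nu$ occurs twice (a de Bruijn word). Assign to the relations disjoint segments of it, each of length $10m$.

Write each segment in the letters $x,y$ or $\bar x,\bar y$, as the table prescribes. In the last four rows, $Y$ is this segment. In the first two rows, cut the segment into ten blocks of length $m$, and insert the nine letters $\bar\theta,\bar\theta^{-1},\bar\theta,\dots,\bar\theta$ between consecutive blocks. Let $\ell$ be the largest length of a relator.

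\begin{lemma}\label{sc}
The presentation satisfies $C'(1/12)$; in particular, $G$ is hyperbolic. A subword of a cyclic relator $\rho$ that is longer than $|\rho|/4$ contains at least two noise letters of $Y$. In the first two rows it also contains an inserted letter.
\end{lemma}

\proof The relators are cyclically reduced and have length at least $10m$. In a left side, $v$ stands between horizontal letters. So any $\nu$ consecutive noise letters of a cyclic relator lie in $Y$, and they determine the relator, its orientation and their position in it. A piece cannot contain $\nu$ such letters, so it has length less than $2\nu+h<10m/12$.

A subword longer than $|\rho|/4$ has more than $2.5m$ letters, and at most $h+9$ of them are not noise letters of $Y$. In the first two rows, a subword without inserted letters has length at most $2m+h<2.5m$. \endproof

\subsection{The graph of tapes}

We define an infinite directed labeled graph $\K$. Its vertices are the words
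$$q\,\bar u_1k\,u_2\ \ (\text{level }0),\qquad \bar u_1k\,u_2\ \ (\text{level }1),\qquad u_2\ \ (\text{level }2),$$
where $q$ is a port and $u_1,u_2\in\Gamma^*$. We abbreviate $q\,\bar u_1k\,u_2$ to $qu$; this word has length $|u|$. The empty word is the base vertex $o$. The edges are as follows.
\begin{itemize}
\item Every vertex $bt$ with first letter $b$ has a horizontal edge to $t$, labeled by $b$.
\item There are loops $x,y$ at every vertex of level $2$, and loops $\bar x,\bar y$ at every vertex of level $1$.
\item For every rule $\theta$, there is an edge $\bar\theta$ from each vertex $\bar u_1k\,l_2w$ to $\bar u_1k\,r_2w$.
\item There is an edge $\theta$ from $qu$ to $(\theta q)(\theta u)$ whenever $\theta$ applies to $u$ and $q$ is a source port of $\theta$.
\end{itemize}
An edge may be traversed backwards, reading the inverse letter. Thus the word $t^{-1}$ labels a path from $o$ to the vertex $t$. The graph is \emph{folded}: distinct edges with the same label never have the same initial vertex or the same terminal vertex. Fix $d\ge1$ such that the lengths of the two ends of any edge differ by at most $d$.

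Suppose the right side $Y$ of a relation (\ref{rel}) labels a path in $\K$ from $s$ to $s'$. In the first two rows this means that there is a $\bar\theta$-edge from $s$ to $s'$. In the other rows it means that $s=s'$ is a vertex of the appropriate level. In each of the six rows, the definition of $\K$ provides an edge $e$ labeled by $v$ from $As$ to $Bs'$. So the relator labels a closed path. We call this path a \emph{cell}, and $e$ its \emph{leading edge}.

Conversely, every vertical edge other than the two loops at $o$ is the leading edge of exactly one cell. Indeed, the relation is determined by the label of the edge and the first letter of its initial vertex.

\begin{lemma}\label{kappa}
One can assign to every edge $e$ of $\K$ an element $\kappa(e)$ of the free group $F(x,y)$ so that:
\begin{enumerate}
\item[(a)] horizontal edges are assigned $1$, and the loops at $o$ are assigned their labels;
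\item[(b)] the product of the values of $\kappa$ along any cell is $1$;
\item[(c)] if $e$ goes from $t$ to $t'$ and has label $b$, then $\kappa(e)=t^{-1}bt'$ in $G$, and $\kappa(e)$ has length at most $\ell^{\max(|t|,|t'|)}$.
\end{enumerate}
\end{lemma}

\proof Use (a) as a definition. For the leading edge $e$ of a cell, from $As$ to $Bs'$, let $\kappa(e)$ be the product of the values of $\kappa$ along the path $Y$ from $s$ to $s'$. This path visits only $s$ and $s'$, and $\max(|s|,|s'|)<\max(|As|,|Bs'|)$. So the recursion is well founded, and (b) and the length estimate follow. By induction, $\kappa(e)=s^{-1}Ys'=(As)^{-1}v(Bs')$ in $G$. \endproof

\subsection{The subgroup and its graph}

For a statement $\sigma=[q,q';u]$ put
$$\zeta(\sigma)=(qu)^{-1}(q'u).$$
This is a word of length $2|u|$. Let $z$ be the word $\zeta(\sigma)$ for the axiom $\sigma$, and put
$$N=\langle x,y,z\rangle\le G.$$

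Let $R\le\infty$ be at least the length of the tape of the axiom. Let $\K_R$ be the subgraph of $\K$ spanned by the vertices of length at most $R$. Identify $qu$ with $q'u$ whenever $[q,q';u]$ is derivable within $R$. Then identify edges that have the same label, the same initial vertex and the same terminal vertex. Call the resulting graph $\G_R$, and put $\G=\G_\infty$.

Identified vertices have equal lengths, so the vertices of $\G_R$ have well-defined lengths. The words $x$, $y$ and $z$ label closed paths at $o$ in $\G_R$. By a cell of $\G_R$ we mean the image of a cell contained in $\K_R$.

\begin{lemma}\label{closed}
(a) The graph $\G_R$ is folded.

(b) Let $\omega$ be a path in $\G_R$ whose vertices have length at most $R-d\ell$. Suppose that its label is a prefix of a cyclic shift $\rho$ of a relator or of its inverse, and that $|\omega|>|\rho|/4$. Then $\omega$ extends to a cell, read with label $\rho$.
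\end{lemma}

\proof (a) Only vertices of level $0$ are identified. No horizontal edge ends at such a vertex, and the horizontal edges leaving $qu$ and $q'u$ have different labels if $q\ne q'$. If $\theta$-edges of $\K_R$ leave both $qu$ and $q'u$, then $q$ and $q'$ are the two source ports of $\theta$. By the rule $\theta$, the initial vertices of these edges are identified if and only if their terminal vertices are. The same argument applies to incoming $\theta$-edges.

(b) By Lemma \ref{sc}, some edge $f$ of $\omega$ corresponds to a letter of $Y$. In the first two rows we may choose an inserted letter. The edge $f$ lies at level $1$ or $2$, so it is an edge of $\K$. Every vertex at that level carries the appropriate noise loops. Hence $Y$ labels a path in $\K$ that passes through $f$ at the given position. This path belongs to a cell, which lies in $\K_R$ by the hypothesis on lengths. By (a), the path $\omega$ runs along this cell. \endproof

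\section{Comparison of paths}

\subsection{Geodesics in the graph}

Two paths in $\G_R$ are \emph{homotopic} if one is obtained from the other by inserting and deleting backtracks and cells. Here a cell may be read from any of its vertices and in either direction. Homotopic paths have the same endpoints.

We use Greendlinger's lemma \cite[Theorem V.4.4]{LS} in the following form. In a $C'(1/12)$ presentation, a non-empty reduced word equal to $1$ in the group contains more than three quarters of a cyclic shift of a relator or of its inverse.

\begin{lemma}\label{convex}
Let $\omega$ be a path in $\G_R$ starting at $o$, and let $g$ be a geodesic word equal in $G$ to the label of $\omega$. Assume that $R\ge d(|\omega|+|g|+\ell)$. Then $g$ labels a path from $o$ that is homotopic to $\omega$.
\end{lemma}

\proof We use the same symbol for a path and its label, and induct on $|\omega|+|g|$. The case of two empty words is trivial. If the label of $\omega$ is not reduced, then $\omega$ has a backtrack, since $\G_R$ is folded, and we delete it. If $\omega$ and $g$ end with the same letter, we remove this letter from both, apply the inductive hypothesis, and put the last edge back.

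Otherwise $\omega g^{-1}$ is a non-empty reduced word. It contains a subword $S$ such that $\rho=ST$ is a cyclic shift of a relator or of its inverse and $|S|>3|\rho|/4$. At most $|\rho|/2$ letters of $S$ belong to $g^{-1}$, because $g$ is geodesic. So the part $\omega_1$ of $S$ lying in $\omega$ is longer than $|\rho|/4$. The vertices of $\omega$ have length at most $d|\omega|$. By Lemma \ref{closed}(b), the path $\omega_1$ extends to a cell with label $\rho$.

If $S=\omega_1$, replace $\omega_1$ by the shorter homotopic path $T^{-1}$ and apply the inductive hypothesis. Otherwise $\omega=\omega_0\omega_1$, $g=g_0g_1$ and $S=\omega_1g_1^{-1}$. The cell shows that $\omega$ is homotopic to a path labeled by $\omega_0T^{-1}g_1$. We apply the inductive hypothesis to the path $\omega_0T^{-1}$ and the geodesic word $g_0$. \endproof

In particular, two paths from $o$ in $\G$ whose labels are equal in $G$ have the same endpoint. The same holds in $\G_R$ if the paths are short enough for the lemma to apply.

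\subsection{Short brackets}

In this subsection $G$ is any hyperbolic group and $N$ is any finitely generated subgroup. Let $y_1\dots y_L$, $L\ge1$, be a word in the generators of $N$ and their inverses. Put $v_i=y_1\dots y_i$.

In a $\delta$-hyperbolic geodesic space, a geodesic lies within $\delta|\log\lambda|+1$ of any path of length $\lambda$ with the same endpoints \cite[Proposition III.H.1.6]{BH}. So there is a constant $C$ such that, for $\Delta=C(\log L+1)$,
\begin{equation}\label{log}
\text{each point of a geodesic $[v_i,v_j]$ is within $\Delta$ of one of $v_i,\dots,v_j$.}
\end{equation}
We take $C$ larger than the lengths of fixed words for the generators of $N$.

\begin{lemma}\label{brackets}
Let $D\ge\max(|y_1\dots y_L|_G,\,3\Delta)$. Then the product $y_1\dots y_L$ has a complete binary bracketing in which every bracket represents an element of $G$-length at most $D$.
\end{lemma}

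\proof It suffices to show that if $j-i\ge2$ and $\mathrm{dist}(v_i,v_j)\le D$, then some $v_r$ with $i<r<j$ is within $D$ of both $v_i$ and $v_j$. If $\mathrm{dist}(v_i,v_j)\le2\Delta$, take $r=i+1$. Otherwise use (\ref{log}) to choose $v_r$ within $\Delta$ of the midpoint of $[v_i,v_j]$. Then $r\ne i,j$. The distances from $v_r$ to the two ends are at most $\frac12\mathrm{dist}(v_i,v_j)+\Delta\le D$. \endproof

\section{Lengths of words}

\subsection{Lengths in the subgroup}

We return to the pair $N\le G$ built from a linking system.

\begin{lemma}\label{upper}
If $\sigma$ is derivable, then $\zeta(\sigma)\in N$ and $|\zeta(\sigma)|_N\le2^{C\,\cx(\sigma)}$. Moreover,
$$\log\Dist_N^G(n)\le C\bigl(n+\max\cx(\sigma)\bigr),$$
where $\sigma$ ranges over the derivable statements with tapes of length at most $dn$.
\end{lemma}

\proof The axiom gives $z$, and a trivial statement gives $1$. Symmetry inverts $\zeta$, and transitivity multiplies two of its values. For a rule $\theta$, let $e$ and $e'$ be the $\theta$-edges leaving $qu$ and $q'u$. By Lemma \ref{kappa}(c),
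\begin{equation}\label{transport}
\zeta[q,q';u]=\kappa(e)\,\zeta[\theta q,\theta q';\theta u]\,\kappa(e')^{-1}\quad\text{in }G.
\end{equation}
Thus each inference within $s$ adds at most $2\ell^s$ to the $N$-length. This proves the first claim.

Let $g\in N$ and $|g|_G\le n$. A word in $x,y,z$ representing $g$ labels a closed path at $o$ in $\G$. By Lemma \ref{convex}, so does a geodesic word for $g$. The latter path has at most $n$ edges, and its vertices have length at most $dn$.

Lift its edges to $\K$. Two consecutive lifts either meet or are separated by a jump from some $qu$ to $q'u$, where $[q,q';u]$ is derivable. By Lemma \ref{kappa}(c), $g$ is the product of the elements $\kappa(e)^{\pm1}$ for the lifted edges and the elements $\zeta[q,q';u]$ for the jumps. There are at most $n$ factors of each kind, and the estimate follows. \endproof

\begin{lemma}\label{lower}
Let $\sigma=[q,q';u]$. If $\zeta(\sigma)\in N$ and $|\zeta(\sigma)|_N\le L$, where $L\ge1$, then $\sigma$ is derivable within $C(|u|+\log L)$.
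\end{lemma}

\proof Write $\zeta(\sigma)$ as a word of length at most $L$ in $x,y,z$. Put $D=\max(2|u|,3\Delta)$, and bracket this word by Lemma \ref{brackets}. Let $R=d(3D+\ell)$. Then $R\le C(|u|+\log L)$.

We claim that a geodesic word for each bracket labels a closed path at $o$ in $\G_R$. For a single generator, this follows from Lemma \ref{convex} applied to its defining word. For a product of two brackets, it follows from the same lemma applied to the concatenation of their closed paths, which has length at most $2D$.

Hence a geodesic word $g$ for $\zeta(\sigma)$ labels a closed path at $o$ in $\G_R$. (This also holds if the original word is empty.) The words $(qu)^{-1}$ and $g\,(q'u)^{-1}$ are equal in $G$. They label paths from $o$ to $qu$ and to $q'u$, respectively. By Lemma \ref{convex}, these two vertices coincide in $\G_R$. That is, $\sigma$ is derivable within $R$. \endproof

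\begin{lemma}\label{exp}
$\Dist_N^G\succeq2^n$.
\end{lemma}

\proof Take $a\in\Gamma$ and put $w=a^{-n}xa^n$. By Lemma \ref{kappa}(c), $w\in N$.

The word $w$ is geodesic. Otherwise choose a geodesic word $g$ with the same value, cancel the common suffix of $w$ and $g$, and apply Greendlinger's lemma to $wg^{-1}$. As in the proof of Lemma \ref{convex}, the word $w$ would contain more than a quarter of a relator. By Lemma \ref{sc} it would then contain two noise letters, which it does not.

Let $L=|w|_N$. By (\ref{log}), there is $b\in N$ such that $b^{-1}a^{-n}$ is represented by a geodesic word of length at most $C(\log L+1)$. A word in $x,y,z$ for $b^{-1}$, followed by $a^{-n}$, labels a path in $\G$ from $o$ to the vertex $a^n$. By Lemma \ref{convex}, so does this geodesic word. Hence $n\le dC(\log L+1)$, while $|w|_G\le2n+1$. \endproof

\begin{lemma}\label{isfree}
If the linking system is $\LL(\DD,c_*)$, where $\DD$ is deterministic and $c_*$ is halting, then $x,y,z$ freely generate $N$.
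\end{lemma}

\proof Let $\mathcal T$ be the set of configurations whose run reaches $c_*$. For $c=(p,u)$ write $c^0=p^0u$ and $c^1=p^1u$. By Lemma \ref{det}, the graph $\G$ is obtained from $\K$ by two kinds of identifications. First, $c^0$ is identified with $c^1$ for each $c\in\mathcal T$. Second, for each $c\in\mathcal T$ other than $c_*$, with successor $c_+$, the edge $e_c^0$ from $c^0$ to $c_+^0$ is identified with the edge $e_c^1$ from $c^1$ to $c_+^1$.

Let $F$ be the free group on $x$, $y$ and a new letter $Z$. Define $\eta\colon\mathcal T\to F$ by
$$\eta(c_*)=Z,\qquad \eta(c)=\kappa(e_c^0)\,\eta(c_+)\,\kappa(e_c^1)^{-1}.$$
This is a valid definition, since every $c\in\mathcal T$ has exactly one run to $c_*$.

Put $\pi(c^1)=\eta(c)$ for $c\in\mathcal T$, and $\pi(t)=1$ for all other vertices of $\K$. For an edge $e$ from $t$ to $t'$, put
$$\hat\kappa(e)=\pi(t)\,\kappa(e)\,\pi(t')^{-1}\in F.$$
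Then $\hat\kappa(e_c^1)=\kappa(e_c^0)=\hat\kappa(e_c^0)$. So $\hat\kappa$ is well defined on the edges of $\G$. Its product along a cell is trivial by Lemma \ref{kappa}(b). Hence its product along a path depends only on the homotopy class of the path.

The closed paths at $o$ labeled by $x$, $y$ and $z$ have products $x$, $y$ and $Z$. If a word in $x,y,z$ is trivial in $G$, then by Lemma \ref{convex} its closed path is homotopic to the empty path. So the corresponding word in $x,y,Z$ is trivial in $F$. \endproof

\subsection{Proofs of main statements}

\noindent{\bf Proof of Theorem \ref{main}.} (b)$\Rightarrow$(a). Build $N\le G$ from the linking system of Lemma \ref{alt}. Lemmas \ref{alt}(c) and \ref{upper} give $\log\Dist_N^G\preceq A_M$.

Let $M$ accept $w$, with $|w|\le n$. Then $\sigma_w$ is derivable. So $\zeta(\sigma_w)$ belongs to $N$, and its $G$-length is at most $Cn$. By Lemmas \ref{lower} and \ref{alt}(b),
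$$\tsp_M(w)\le C\bigl(n+\log\Dist_N^G(Cn)\bigr).$$
Thus $A_M\preceq\log\Dist_N^G$. The additional properties come from Lemmas \ref{sc} and \ref{exp}.

(a)$\Rightarrow$(b). Consider the following alternating machine $M$, whose input is a word $g$ in the generators of $G$. It existentially chooses one of two options.
\begin{itemize}
\item It checks that $g$ is equal in $G$ to $1$, to a generator of $N$, or to the inverse of a generator. If so, it accepts.
\item It guesses words $g'$ and $g''$ and checks that $g=g'g''$ in $G$. Then it branches universally, and starts afresh on $g'$ in one branch and on $g''$ in the other.
\end{itemize}
The checks use Dehn's algorithm, which works in linear space and polynomial time in a hyperbolic group.

An accepting tree for $g$ expresses $g$ as a product of generators of $N$ and their inverses, with at most one factor for each leaf. So $M$ accepts only words representing elements of $N$, and $2^{\tsp_M(g)}\ge|g|_N$.

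Conversely, let $g$ be a word of length at most $n$ representing an element of $N$, and let $L=\max(|g|_N,1)$. Lemma \ref{brackets} gives an accepting tree in which all guessed words have length at most $D=C(n+\log L)$. Its configurations have length $O(D)$, and it has at most $LD^C$ vertices. So $\tsp_M(g)\le C(n+\log L)$. Hence $M$ accepts exactly the words representing elements of $N$, and $A_M\sim\log\Dist_N^G$. $\Box$

\medskip

\noindent{\bf Proof of Corollary \ref{exact}.} If $\Dist_N^G\sim2^g$, then $\log\Dist_N^G\sim g$, and Theorem \ref{main} applies.

For the converse, Theorem \ref{main} gives a pair $N\le G$ such that $E=\log\Dist_N^G$ is equivalent to $g$ and $\Dist_N^G\succeq2^n$. Both $E$ and $g$ grow at least linearly, so the linear term in (\ref{prec}) can be absorbed. Thus there is an integer $c$ with $E(n)\le cg(cn)$ and $g(n)\le cE(cn)$. Superadditivity gives $cg(n)\le g(cn)$. Therefore
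$$E(n)\le g(c^2n)\qquad\text{and}\qquad g(n)\le g(cn)/c\le E(c^2n).$$
So $\Dist_N^G\sim2^g$. $\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{free}.} Let $\RR$ be the machine of Lemma \ref{restart}. The systems $\LL(\RR,c_M)$ differ only in their axioms, so they all define the same group $G_0$. Given $M$, let $N=\langle x,y,z\rangle$ be the subgroup defined by the axiom $\sigma(c_M)$. It is free of rank $3$ by Lemma \ref{isfree}, and $\Dist_N^{G_0}\succeq2^n$ by Lemma \ref{exp}.

Lemmas \ref{restart}(b), \ref{det} and \ref{upper} give $\log\Dist_N^{G_0}\preceq S_M$.

For an input $w$ of $M$, put $g_w=\zeta(\sigma(c(w)))$. This word is computable in linear time. By Lemmas \ref{upper} and \ref{lower}, it belongs to $N$ if and only if $\sigma(c(w))$ is derivable. By Lemmas \ref{det} and \ref{restart}(a), this happens if and only if $M$ accepts $w$. In that case, for $|w|\le n$, Lemmas \ref{lower}, \ref{det} and \ref{restart}(a) give
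$$space_M(w)\le C\bigl(n+\log\Dist_N^{G_0}(Cn)\bigr).$$
So $S_M\preceq\log\Dist_N^{G_0}$. The assertion about superadditive functions follows as in the preceding proof. $\Box$

\medskip

\noindent{\bf Proof of Corollary \ref{beta}.} (c)$\Rightarrow$(b). Consider the following deterministic machine. On an input of large length $n$, it puts $m=\lfloor\log\log n\rfloor$ and computes an approximation $\beta_m$ of $\beta$ with error $O(2^{-m})$. This takes space at most $2^{2^m}\le n$, and we may truncate $\beta_m$ to $m$ binary places. Since $2^{-m}<2/\log n$, the integer $j=\lfloor\beta_m\lfloor\log n\rfloor\rfloor$ equals $\beta\log n+O(1)$. The machine marks $2^j$ cells and accepts. Its space function is equivalent to the superadditive function $n^\beta$, so Theorem \ref{free} applies.

(b)$\Rightarrow$(a) is obvious.

(a)$\Rightarrow$(c). For $0<\beta<1$ the function $2^{n^\beta}$ is subexponential and not linear, which is excluded by \cite[Proposition 2.6]{K}. The number $1$ is computable. So assume that $\beta>1$.

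By Theorem \ref{main}, $n^\beta\sim A_M$ for some $M$. Let $\phi(n)$ be the maximum of $s(w)$ over the accepted inputs of length at most $n$. By Lemma \ref{horn}(a), $\phi\sim n^\beta$. Since $\beta>1$, it follows that
$$n^\beta/C\le\phi(n)\le Cn^\beta\quad\text{for all large }n.$$
Fix an integer $b>\beta$. For large $n$ we can compute $\phi(n)$ by examining all $w$ with $|w|\le n$ and all $s\le n^b$. By Lemma \ref{horn}(b), this takes space $O(n^{2b})$.

Now take $n=2^{2^j}$. Then $2^{-j}\lfloor\log\phi(n)\rfloor=\beta+O(2^{-j})$, and this number is computed in space $O(2^{2b\cdot2^j})$. Choose $j=m-j_0$ for a sufficiently large constant $j_0$. For all large $m$ the space is at most $2^{2^m}$, and the error is $O(2^{-m})$. $\Box$

\medskip

\noindent{\bf Proof of Corollary \ref{member}.} (a) The alternating machine in the proof of Theorem \ref{main} accepts exactly the words representing elements of $N$. Under the hypothesis, its tree space is polynomially bounded. By Lemma \ref{horn}, its language is decidable in polynomial space.

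(b) Apply Theorem \ref{free} to a machine that decides the truth of quantified Boolean formulas in linear space. The resulting subgroup has distortion $\sim2^n$ and PSPACE-hard membership problem. That problem lies in PSPACE by (a).

(c) Apply Theorem \ref{free} to a machine accepting a non-recursive language. $\Box$

\end{document}
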